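\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Anosov subgroups of maximal dimension in arithmetic orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40 (primary); 11E12, 20F67 (secondary)}
\keywords{Arithmetic lattice, quadratic form, convex cocompact group, Anosov subgroup, cohomological dimension}

\begin{abstract}
Let $\Delta$ be a non-uniform arithmetic lattice in $\OO(n,1)$. We prove that $\Delta$ contains a convex cocompact subgroup of cohomological dimension $n-1$, the largest value possible. We also determine the largest dimension of an Anosov subgroup in every lattice of $\OO(n,2)$ with $n\geqslant 3$ odd. In particular, no closed hyperbolic $3$-manifold group is an Anosov subgroup of $\Sp_4(\ZZ)$, whereas all other commensurability classes of lattices in $\Sp_4(\RR)$ have such subgroups.
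\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a lattice in a simple real Lie group, and let $a(\Delta)$ be the largest virtual cohomological dimension of an Anosov subgroup of $\Delta$, in the sense of Labourie \cite{La} and Guichard--Wienhard \cite{GW}. In real rank one, these are the convex cocompact subgroups. The Lie group alone gives an upper bound for $a(\Delta)$. How much of it is lost inside a given lattice? The first case of this question is that of a cusped hyperbolic $n$-manifold: does its fundamental group contain a convex cocompact subgroup of dimension $n-1$?

For $n=3$ the answer is yes. Closed quasi-Fuchsian surfaces were constructed by Masters--Zhang \cite{MZ} in knot complements and by Baker--Cooper \cite{BC} in general, and Cooper--Futer \cite{CF} and Kahn--Wright \cite{KW} showed that they are ubiquitous. For arithmetic manifolds of dimension $n\leqslant 4$ one can simply use closed totally geodesic hypersurfaces. For $n\geqslant 5$ there are none, since an indefinite rational quadratic form in five or more variables represents zero. The best lower bound known to us in large dimension is about $n/2$. It comes from the closed totally geodesic submanifolds obtained by transfer of quadratic forms from real quadratic fields, see \cite{BBKS}.

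Our first result answers the question for all arithmetic lattices.

\medskip\noindent
THEOREM A. {\it Let $n\geqslant 2$ and let $\Delta$ be a non-uniform arithmetic lattice in $\OO(n,1)$. Then $\Delta$ contains a convex cocompact subgroup of cohomological dimension $n-1$, and $a(\Delta)=n-1$.}

\medskip
To state the second one, we say that a quadratic form over a totally real number field has {\it type} $(n,q)$ if its signature is $(n,q)$ at one real place and $(n+q,0)$ at all the others. Such a form defines a commensurability class of lattices in $\OO(n,q)$.

\medskip\noindent
THEOREM B. {\it Let $n\geqslant 3$, let $V$ be a quadratic form of type $(n,2)$, and let $\Delta$ be a lattice defined by $V$.

If $V$ has Witt index two, then $a(\Delta)=n-1$.

If $V$ is anisotropic, or if $n=3$ and $V$ has Witt index one, then $a(\Delta)=n$, and this value is attained by the fundamental group of a closed hyperbolic $n$-manifold.}

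\medskip
For odd $n$, Theorem B covers every lattice of $\OO(n,2)$. For even $n$ it leaves out the lattices that are not defined by quadratic forms, and the case where $n=4$ and the Witt index is one. In that last case we only prove $a(\Delta)\in\{3,4\}$.

The case $n=3$ is related to the search for $3$-manifold groups in lattices of higher rank. Long--Reid \cite{LR} found thin closed hyperbolic $3$-manifold groups in certain lattices of $\SL_4(\RR)$, and Lee \cite{Lee} recently found Zariski dense hyperbolic $3$-manifold groups in $\SL_4(\ZZ)$. Theorem B implies that $\Sp_4(\ZZ)$ has no Anosov subgroup of dimension $3$, and that this singles out its commensurability class among the lattices of $\Sp_4(\RR)$ (Corollary \ref{sp4}). We do not know whether a closed hyperbolic $3$-manifold group can embed in $\Sp_4(\ZZ)$ without being Anosov.

\subsection*{Strategy of proofs}

Cutting congruence covers of arithmetic manifolds along totally geodesic hypersurfaces goes back to Millson \cite{Mi}; see also \cite{BHW}. The subgroup of Theorem A is the fundamental group of one of the resulting pieces. The hypersurfaces have to meet two competing requirements:

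\smallskip\noindent
(i) they cut every cusp cross-section into cells, so that no parabolic element survives;

\noindent
(ii) they are so sparse that the limit set of the piece still disconnects the sphere at infinity.

\smallskip
We achieve both by choosing the hypersurfaces at random. In a cover of prime level $p$ there are $p$ parallel candidates in each of $n-1$ directions at each cusp, while the volume is only polynomial in $p$. If each candidate is kept with probability $p^{-1/2}$, then (i) holds, and yet only boundedly many of the chosen hypersurfaces come close to any point of the thick part. An induction on scales then gives (ii). The outcome is more precise than Theorem A.

\medskip\noindent
THEOREM $\mathrm{A}'$. {\it Let $\Delta$ be as in Theorem A, and let $Y_1,Y_2$ be disjoint non-empty closed subsets of the sphere at infinity. Then $\Delta$ contains a torsion-free convex cocompact subgroup whose limit set
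\begin{itemize}
\item is disjoint from $Y_1\cup Y_2$;
\item meets every path from $Y_1$ to $Y_2$.
\end{itemize}}

\smallskip
This is an analogue in all dimensions of the ubiquity theorem of \cite{CF}, although we do not claim that our subgroups are closed manifold groups.

The lower bounds in Theorem B come from subforms of type $(n,1)$, together with Theorem A. The upper bound combines two known ideas. The first is that a conical limit point cannot be a cusp \cite{BeM}. In rank two, this forces the limit set of an Anosov subgroup to avoid a whole subvariety attached to a rational totally isotropic subspace. The second, used by Canary--Tsouvkas \cite{CT}, is to bound the dimension of the group by embedding its boundary in a manifold. The avoided subvariety lets us lower the dimension of that manifold by one.

\subsection*{Outline of the paper}

Sections \ref{s:qf} and \ref{s:an} collect what we need on quadratic forms and on Anosov subgroups. Sections \ref{s:hyp} and \ref{s:sparse} contain elementary estimates. The hypersurfaces are chosen in Section \ref{s:choice}, and the group of a piece is studied in Section \ref{s:ch}. Section \ref{s:up} gives the upper bounds in signature $(n,2)$. The theorems are proved in Section \ref{s:pf} and applied to $\Sp_4(\ZZ)$ and $\SL_m(\ZZ)$ in Section \ref{s:app}.

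\section{Quadratic forms}\label{s:qf}

We refer to \cite{S} for quadratic forms and to \cite{Bor}, \cite{Mo} for arithmetic groups. All forms are non-degenerate, and $\la\, ,\ra$ denotes the bilinear form.

Let $V$ be a form of type $(n,q)$ over a totally real field $F$, with $n\geqslant 2$ and $q\geqslant 1$. Let $V_\RR$ be its completion at the indefinite place, and let $L\subset V$ be a lattice over the ring of integers of $F$. A subgroup of $\OO(V_\RR)$ commensurable with $\OO(L)$ is said to be {\it defined by $V$}. It is a lattice, and it is uniform if and only if $V$ is anisotropic. We use two classification results, both up to conjugacy:
\begin{itemize}
\item Every non-uniform arithmetic lattice in $\OO(n,1)$ is defined by an isotropic form over $\QQ$; see \cite{LM}, \cite{Mo}.
\item If $n\geqslant 3$ is odd, every lattice in $\OO(n,2)$ is defined by a form of type $(n,2)$. This is Margulis' arithmeticity theorem together with the classification of groups of type $B$; see \cite{Mo}.
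\end{itemize}

Suppose that $V=W\oplus W'$ is an orthogonal sum. We may take $L$ to be the sum of a lattice in $W$ and a lattice in $W'$. Hence a lattice defined by $W$, extended by the identity on $W'$, is virtually contained in any lattice defined by $V$.

\begin{lemma}\label{subform}
Let $V$ be a form of type $(n,2)$ over $F$, with $n\geqslant 3$.
\begin{enumerate}
\item[(i)] $V$ is isotropic if and only if $F=\QQ$. If $F=\QQ$ and $n\geqslant 5$, then $V$ has Witt index two.
\item[(ii)] If $V$ has Witt index two, or if $F=\QQ$ and $n=4$, then $V$ has an isotropic subform of type $(n,1)$.
\item[(iii)] If $V$ is anisotropic, or if $n=3$ and $V$ has Witt index one, then $V$ has an anisotropic subform of type $(n,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F\neq\QQ$, then $V$ is definite at some place. If $F=\QQ$, then Meyer's theorem gives $V\simeq\la 1,-1\ra\oplus V_0$ with $V_0$ of signature $(n-1,1)$, and it applies again to $V_0$ when $n\geqslant 5$. This proves (i).

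The orthogonal complement of a vector of $V$ that is negative in $V_\RR$ has type $(n,1)$. It meets every totally isotropic plane non-trivially, and it has dimension $5$ when $n=4$. This gives (ii), and also (iii) for anisotropic $V$.

Finally, let $n=3$ and suppose that $V_0$ is anisotropic. Since $V_0$ is indefinite, the Hasse--Minkowski theorem gives a prime $p$ such that $V_0$ is anisotropic over $\QQ_p$. Choose a rational number $c>0$ in the same $p$-adic square class as $\det(V_0)$. The hyperbolic plane represents $c$, so $W=V_0\oplus\la c\ra$ is a subform of $V$ of signature $(3,1)$. Over $\QQ_p$ it is a quaternary form of square determinant, hence either anisotropic or hyperbolic. It is not hyperbolic, because it contains the anisotropic ternary form $V_0$.
\end{proof}

\section{Anosov subgroups}\label{s:an}

We write $s_1(g)\geqslant s_2(g)\geqslant\cdots$ for the singular values of a real matrix $g$.

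\begin{defn}
A finitely generated subgroup $\Gamma$ of $\mathrm{GL}_m(\RR)$, with word length $|\cdot|$, is {\it $i$-Anosov} if there are $c,c'>0$ such that
$$\log\big(s_i(\gamma)/s_{i+1}(\gamma)\big)\geqslant c|\gamma|-c'\qquad\text{for all }\gamma\in\Gamma.$$
\end{defn}

This agrees with the definition of \cite{La}, \cite{GW}; see \cite{KLP}, \cite{BPS}. A subgroup of $\OO(n,1)$ is Anosov if it is $1$-Anosov, which amounts to being convex cocompact. It is then also $1$-Anosov in $\OO(n,2)$, since only a singular value equal to $1$ is added. A subgroup of $\OO(n,2)$ with $n\geqslant 3$ is Anosov, for some proper parabolic subgroup, if and only if it is $1$-Anosov or $2$-Anosov.

Two totally isotropic subspaces $x,y$ of the same dimension are called {\it transverse} if $x\cap y^\perp=0$. The following properties are standard; see \cite{GW}, \cite{GGKW}, \cite{KLP}, \cite{BPS}.

\begin{theo}\label{anosov}
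Let $n\geqslant 3$ and $i\in\{1,2\}$, and let $\Gamma\subset\OO(n,2)$ be $i$-Anosov. Then $\Gamma$ is word hyperbolic, and there is a continuous equivariant map $\xi$ from $\partial\Gamma$ to the space of totally isotropic subspaces of dimension $i$ such that:
\begin{enumerate}
\item[(i)] $\xi(\eta)$ and $\xi(\zeta)$ are transverse whenever $\eta\neq\zeta$;
\item[(ii)] if $\gamma_k\to\beta\in\partial\Gamma$ and $\gamma_k^{-1}\to\eta\in\partial\Gamma$, then $\gamma_kx\to\xi(\beta)$ for every $x$ transverse to $\xi(\eta)$.
\end{enumerate}
\end{theo}

By Selberg's lemma, we may compute $a(\Delta)$ using torsion-free subgroups only. It depends only on the commensurability class of $\Delta$.

\begin{lemma}\label{dim}
Let $\Gamma$ be a non-trivial torsion-free word hyperbolic group, and let $m\geqslant 1$.
\begin{enumerate}
\item[(i)] If $\partial\Gamma$ embeds as a proper subset of a connected $m$-manifold, then $\cd(\Gamma)\leqslant m$.
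\item[(ii)] If $\partial\Gamma$ embeds in the sphere $S^m$ with disconnected complement, then $\cd(\Gamma)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bestvina--Mess \cite{BM}, $\cd(\Gamma)-1$ is the top degree in which the reduced integral \v{C}ech cohomology of $\partial\Gamma$ is non-zero. In (i), this cohomology is the direct limit of that of open neighbourhoods with no compact component, so it vanishes in degrees $\geqslant m$. In (ii), it is moreover non-zero in degree $m-1$, by Alexander duality.
\end{proof}

\section{Hyperplanes and horoballs}\label{s:hyp}

From here to the end of Section \ref{s:ch}, we fix an isotropic form $V$ over $\QQ$ of signature $(n,1)$, with $n\geqslant 2$, and a lattice $L\subset V$ on which $\la\, ,\ra$ takes integer values. Hyperbolic space $X$ is one sheet of the hyperboloid $\la x,x\ra=-1$ in $V_\RR$, and $G$ is the subgroup of $\OO(L)$ that preserves $X$.

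Let $E$ be the set of primitive isotropic vectors $e\in L$ for which the function
$$b_e(x)=-\la x,e\ra$$
is positive on $X$. We identify $E$ with the set of {\it rational points} of $\partial X$. The function $\log b_e$ is a Busemann function, so it is $1$-Lipschitz. For $0<\tau\leqslant 1/2$ set
$$B_e(\tau)=\{x\in X: b_e(x)<\tau\},\qquad X_\tau=X\setminus\bigcup_{e\in E}B_e(\tau).$$
The open horoballs $B_e(\tau)$ are pairwise disjoint, since $2b_e(x)b_{e'}(x)\geqslant-\la e,e'\ra\geqslant 1$ for $e\neq e'$. By reduction theory \cite{Bor}, the group $G$ has finitely many orbits in $E$ and acts cocompactly on $X_\tau$.

A vector $v\in L$ with $\la v,v\ra>0$ is called {\it positive}. It defines a hyperplane $P_v=X\cap v^\perp$.

\begin{lemma}\label{height}
Let $v\in L$ be positive and let $e\in E$. If $\la v,e\ra\neq 0$, then $b_e\geqslant\la v,v\ra^{-1/2}$ on $P_v$.
\end{lemma}

\begin{proof}
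The orthogonal projection $e'$ of $e$ to $v^\perp$ satisfies
$$\la e',e'\ra=-\la v,e\ra^2/\la v,v\ra\leqslant-1/\la v,v\ra.$$
For $x\in P_v$ we have $b_e(x)=-\la x,e'\ra$, and the reverse Cauchy--Schwarz inequality concludes the proof.
\end{proof}

To describe the other hyperplanes, we put $e$ at infinity in the upper half-space model. Choose an isotropic vector $f\in V_\RR$ with $\la e,f\ra=-1$, and identify $\{e,f\}^\perp\simeq e^\perp/\RR e$ with the Euclidean space $\RR^{n-1}$. The points of $X$ are
$$x=\frac1h\Big(f+y+\frac{|y|^2+h^2}{2}\,e\Big),\qquad y\in\RR^{n-1},\ h>0,$$
and $b_e(x)=1/h$. If $v=\bar v+ce$ with $\bar v\in\RR^{n-1}$ non-zero, then $P_v$ is the vertical hyperplane
\begin{equation}\label{vertical}
P_v=\{(y,h): y\cdot\bar v=c\}.
\end{equation}

Fix a point $o\in X$ lying on none of the countably many $P_v$, and give $\partial X$ the angular metric seen from $o$.

\begin{defn}
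The {\it cap} $D_v\subset\partial X$ is the ideal boundary of the closed half-space bounded by $P_v$ that does not contain $o$.
\end{defn}

The cap is a closed ball whose radius $r<\pi/2$ satisfies $\cos r=\tanh d(o,P_v)$. Since rational lines are dense in $V_\RR$, every point of $\partial X$ is interior to arbitrarily small caps.

\begin{lemma}\label{scale}
For every $M\geqslant 1$ there is $R_0(M)>0$ with the following property. Let $\zeta\in\partial X$ and $t>0$. Consider the caps that have radius in $(t/M,t]$ and distance at most $Mt$ from $\zeta$. Then their hyperplanes all meet one closed ball of radius $R_0(M)$ in $X$.
\end{lemma}

\begin{proof}
We use the Poincar\'e ball centred at $o$. If a cap has radius $r$, the point $z$ of its hyperplane nearest to $o$ lies on the ray to the centre of the cap, and $|z|=\tan(\pi/4-r/2)$. Hence $r/2\leqslant 1-|z|\leqslant r$. For two caps as in the statement, the corresponding points satisfy $|z-z'|\leqslant(2M+4)t\leqslant 6Mt$, and both $1-|z|^2$ and $1-|z'|^2$ exceed $t/(2M)$. Therefore
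$$\cosh d(z,z')=1+\frac{2|z-z'|^2}{(1-|z|^2)(1-|z'|^2)}\leqslant 1+288M^4.\qedhere$$
\end{proof}

\section{Sparse families of balls}\label{s:sparse}

The next lemma is a deterministic counterpart of the fact that scale invariant random families of balls have small clusters at low density, cf.\ \cite{BrC}. The induction on scales is of the kind used by G\'acs \cite{Ga}.

\begin{lemma}\label{sparse}
Let $K\geqslant 1$ be an integer and set $M=3K+1$. Let $\mathcal D$ be a family of caps such that, for all $\zeta\in\partial X$ and $t>0$, at most $K$ members have radius in $(t/M,t]$ and distance at most $Mt$ from $\zeta$.

If finitely many members of $\mathcal D$, all of radius at most $t$, have a connected union, then this union has diameter at most $Mt$.
\end{lemma}

\begin{proof}
We argue by induction on the least $k\geqslant 1$ such that all the given radii exceed $t/M^k$. Call one of the given caps {\it large} if its radius exceeds $t/M$. Call a connected component of the union of the remaining ones a {\it cluster}. If $k=1$ there are no clusters. Otherwise the induction hypothesis, applied with $t/M$, shows that each cluster has diameter at most $t$.

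Let $\zeta,\zeta'$ be points of the union. Join them by a shortest chain of large caps and clusters in which consecutive terms meet. No term is repeated, and no two clusters are consecutive. An initial segment with at most $K$ large caps thus has at most $K+1$ clusters, and it lies within distance
$$2Kt+(K+1)t=Mt$$
of $\zeta$. If the chain had more than $K$ large caps, the first $K+1$ of them would all have distance at most $Mt$ from $\zeta$, contrary to the hypothesis. So the whole chain is such a segment, and the distance from $\zeta$ to $\zeta'$ is at most $Mt$.
\end{proof}

\section{Choosing the hyperplanes}\label{s:choice}

Let $U\subset L$ be a finite set of positive vectors. Let $e_1,\dots,e_l$ represent the orbits of $G$ in $E$. For each $i$, choose $v_{i,1},\dots,v_{i,n-1}\in L\cap e_i^\perp$ whose images form a basis of $e_i^\perp/\RR e_i$. These vectors are positive. Take $N$ so large that
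$$S=\{v\in L: 0<\la v,v\ra\leqslant N\}$$
contains $U$ and all the $v_{i,j}$. The set $S$ is $G$-invariant. A compact subset of $X$ meets $P_v$ for only finitely many $v\in S$, because these $v$ lie in a bounded part of $V_\RR$.

Given $A\subset S$, we call $D_v$ with $v\in A$ a {\it maximal cap} of $A$ if it is not properly contained in any $D_w$ with $w\in A$. Only finitely many caps of $A$ have radius above a given positive number, so each one is contained in a maximal cap.

\begin{prop}\label{choice}
There is an integer $K\geqslant 1$ such that, for every $R>0$, there exist a prime $p\geqslant 3$ and a set $A$ with $U\subset A\subset S$ and the following properties.
\begin{enumerate}
\item[(i)] $A$ is the intersection of $S$ with a union of cosets of $pL$.
\item[(ii)] For every $e\in E$, the set $A\cap e^\perp$ spans $e^\perp/\RR e$.
\item[(iii)] If $v\in A\setminus U$, then $d(o,P_v)>R$.
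\item[(iv)] Every closed ball of radius $R$ in $X$ meets the hyperplanes of at most $K$ maximal caps of $A$.
\end{enumerate}
\end{prop}

The essential point is that $K$ does not depend on $R$.

\begin{proof}
Set $m=(n+1)^2$. Let $K_1$ bound the number of vectors of norm at most $N$ in each of the positive definite lattices $(L\cap e_i^\perp)/\ZZ e_i$, and set
$$K=\max(2K_1,\,2m+|U|).$$

Given $R$, let $\tau=\min(1/2,\,N^{-1/2}\exp(-R))$. Choose a compact set $Z\subset X$ with $o\in Z$ and $X_\tau\subset GZ$. Let $\Phi$ be the finite set consisting of $U$ and of all $v\in S$ with $d(Z,P_v)\leqslant R$. We only consider primes $p\geqslant 3$ so large that $\Phi$ injects into $L/pL$. The same then holds for $g\Phi$, for every $g\in G$. Note that the image of $G$ in $\mathrm{GL}(L/pL)$ has at most $p^m$ elements.

Let $\Omega\subset L/pL$ be a random set that contains each element independently with probability $p^{-1/2}$. Consider the following three events.
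\begin{enumerate}
\item[(1)] For some $g\in G$ and some $i,j$, the set $\Omega$ contains none of the classes of $g(v_{i,j}+ke_i)$, $0\leqslant k<p$.
\item[(2)] For some $g\in G$, the set $\Omega$ contains the classes of at least $2m+1$ elements of $g\Phi$.
\item[(3)] The set $\Omega$ contains the class of an element of $\Phi$.
\end{enumerate}
The $p$ classes in (1) are distinct, since $e_i$ is primitive. Hence the three probabilities are at most
$$p^m\,l\,(n-1)\exp(-\sqrt p\,),\qquad p^m\,|\Phi|^{2m+1}p^{-(2m+1)/2},\qquad |\Phi|\,p^{-1/2}.$$
They all tend to $0$ as $p\to\infty$. We can therefore fix $p$ and $\Omega$ such that none of the events occurs. Let $A$ be the set of $v\in S$ whose class lies in $\Omega$ or is the class of an element of $U$. Then $U\subset A$, and (i) holds.

Let $e=ge_i\in E$. The vectors $g(v_{i,j}+ke_i)$ have the same norm as $v_{i,j}$, so they belong to $S$. As (1) fails, $A$ contains one of them for each $j$. This gives (ii).

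If $v\in A$ and $d(o,P_v)\leqslant R$, then $v\in\Phi$. As (3) fails, $v$ is congruent to an element of $U$, and is equal to it because $\Phi$ injects into $L/pL$. This gives (iii).

For (iv), let $x$ be the centre of the ball. Suppose first that $x\in X_\tau$, say $x\in gZ$. Every $v\in A$ whose hyperplane meets the ball belongs to $g\Phi$. As (2) fails, there are at most $2m+|U|$ of these.

Suppose now that $x\in B_e(\tau)$ for some $e\in E$. Then $b_e<N^{-1/2}$ on the ball. By Lemma \ref{height}, every $v\in A$ whose hyperplane meets the ball is orthogonal to $e$. By \eqref{vertical}, these hyperplanes are vertical and fall into at most $K_1$ families of parallel ones. Parallel vertical hyperplanes on the same side of $o$ have nested caps. Each family thus contributes at most two maximal caps, for a total of at most $2K_1$.
\end{proof}

\section{The group of a chamber}\label{s:ch}

Let $p$ and $A$ be as in Proposition \ref{choice}. The kernel $G(p)$ of $G\to\mathrm{GL}(L/pL)$ is torsion-free, and it preserves $A$ by (i). It therefore permutes the {\it chambers}, that is, the closures of the components of $X\setminus\bigcup_{v\in A}P_v$. Let $C$ be the chamber that contains $o$. Let $\Gamma$ be its stabilizer in $G(p)$, and let $\Lambda$ be the limit set of $\Gamma$. The ideal boundary of $C$ is
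$$\partial_\infty C=\partial X\setminus\bigcup_{v\in A}\mathrm{int}(D_v).$$
It consists of the end points of the rays from $o$ that stay in $C$.

\begin{prop}\label{chamber}
\begin{enumerate}
\item[(i)] We have $\Lambda=\partial_\infty C\setminus E$, and every point of $\Lambda$ is a conical limit point of $\Gamma$.
\item[(ii)] Every point of $\partial X\setminus\Lambda$ has a neighbourhood covered by finitely many maximal caps of $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\tau\leqslant 1/2$ so small that $o\in X_\tau$. We first check that $C\cap X_\tau$ lies within bounded distance of the orbit $\Gamma o$. Let $Z$ be a compact set with $X_\tau\subset G(p)Z$. Only finitely many chambers meet $Z$. Let $g_1^{-1}C,\dots,g_k^{-1}C$, with $g_j\in G(p)$, be those in the $G(p)$-orbit of $C$. If $x\in C\cap gZ$ with $g\in G(p)$, then $g^{-1}C=g_j^{-1}C$ for some $j$. Hence $gg_j^{-1}\in\Gamma$ and $x\in\Gamma g_jZ$, as required.

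Let $\zeta\in\partial_\infty C\setminus E$. The ray from $o$ to $\zeta$ lies in $C$. If it eventually stayed outside $X_\tau$, it would stay in a single horoball $B_e(\tau)$, and we would have $\zeta=e$. So it contains points of $C\cap X_\tau$ arbitrarily far from $o$. These are within bounded distance of $\Gamma o$, and $\zeta$ is a conical limit point.

Now let $e\in E$, and put $e$ at infinity. By Proposition \ref{choice} (ii), there are $v_1,\dots,v_{n-1}\in A\cap e^\perp$ whose images form a basis of $\RR^{n-1}$. By Proposition \ref{choice} (i), we have $v_j+kpe\in A$ for all $k\in\ZZ$. In view of \eqref{vertical}, some $2(n-1)$ of the corresponding hyperplanes bound a region $Q\times(0,\infty)$ that contains $C$, where $Q\subset\RR^{n-1}$ is a compact parallelepiped. It follows that
$$\Gamma o\subset C\cap X_\tau\subset Q\times(0,1/\tau],$$
so $e\notin\Lambda$. Since $\Lambda\subset\partial_\infty C$, this completes the proof of (i).

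The caps of these $2(n-1)$ hyperplanes cover $\partial X\setminus Q$, which is a neighbourhood of $e$. By (i), any point outside $\Lambda\cup E$ is interior to a cap of $A$. Replacing caps by maximal ones, we obtain (ii).
\end{proof}

\section{Upper bounds in signature $(n,2)$}\label{s:up}

In this section $V_\RR$ is a real form of signature $(n,2)$ with $n\geqslant 3$. We let $\Gamma\subset\OO(V_\RR)$ be a non-trivial torsion-free $i$-Anosov subgroup, with $i\in\{1,2\}$, and we let $\xi$ be its boundary map. If $\Pi$ is a totally isotropic plane, then $\Pi^\perp/\Pi$ is positive definite, so
\begin{equation}\label{perp}
\text{every isotropic vector of $\Pi^\perp$ belongs to $\Pi$.}
\end{equation}

We begin with the well-known bound that involves no arithmetic.

\begin{lemma}\label{easy}
We have $\cd(\Gamma)\leqslant n$.
\end{lemma}

\begin{proof}
The isotropic lines of $V_\RR$ form a connected $n$-manifold. If $i=1$, then $\xi$ embeds $\partial\Gamma$ in it. The image is proper, because no two of its distinct lines are orthogonal. If $i=2$, fix a negative vector $z$. The hyperplane $z^\perp$ contains no totally isotropic plane, so $\eta\mapsto\xi(\eta)\cap z^\perp$ is again an embedding with proper image. In both cases Lemma \ref{dim} (i) applies.
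\end{proof}

\begin{lemma}\label{contract}
For every $\eta\in\partial\Gamma$ there is a sequence $\gamma_k\in\Gamma$ such that
\begin{enumerate}
\item[(i)] $\gamma_k\omega\to 0$ for every $\omega$ in the subspace $\xi(\eta)\wedge\xi(\eta)^\perp$ of $\bigwedge^2V_\RR$;
\item[(ii)] if $i=2$, then $\gamma_ku\to 0$ for every $u\in\xi(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma_k^{-1}$ run along a geodesic ray from $1$ to $\eta$ in a Cayley graph of $\Gamma$. After passing to a subsequence, $\gamma_k\eta\to\alpha$ and $\gamma_k\to\beta$ for some $\alpha,\beta\in\partial\Gamma$. The translated ray from $\gamma_k$ to $\gamma_k\eta$ passes through $1$, so $\alpha\neq\beta$.

Fix $\zeta\neq\eta$ in $\partial\Gamma$. By Theorem \ref{anosov}, the pairs $(\gamma_k\xi(\eta),\gamma_k\xi(\zeta))$ converge to the transverse pair $(\xi(\alpha),\xi(\beta))$. By Witt's theorem, $\OO(V_\RR)$ is transitive on transverse pairs. Hence there is a convergent sequence $g_k$ in $\OO(V_\RR)$ such that $h_k=g_k\gamma_k$ preserves both $\xi(\eta)$ and $\xi(\zeta)$. The limit of $g_k$ sends $\xi(\beta)$ to $\xi(\zeta)$. Thus Theorem \ref{anosov} (ii) gives $h_kx\to\xi(\zeta)$ for all $x$ transverse to $\xi(\eta)$.

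Identify the Lie algebra of $\OO(V_\RR)$ equivariantly with $\bigwedge^2V_\RR$. The subspace $\mathfrak u=\xi(\eta)\wedge\xi(\eta)^\perp$ is the Lie algebra of the unipotent radical of the stabilizer of $\xi(\eta)$. The map $\omega\mapsto\exp(\omega)\xi(\zeta)$ is a homeomorphism from $\mathfrak u$ onto the open Bruhat cell of subspaces transverse to $\xi(\eta)$. For $\omega\in\mathfrak u$ we have $h_k\omega\in\mathfrak u$ and
$$\exp(h_k\omega)\,\xi(\zeta)=h_k\exp(\omega)\,\xi(\zeta)\longrightarrow\xi(\zeta).$$
Therefore $h_k\omega\to 0$. Since $g_k$ converges, this proves (i).

If $i=2$, the space $W=(\xi(\eta)\oplus\xi(\zeta))^\perp$ is positive definite of dimension $n-2>0$, and $h_k$ acts on it by isometries. Take a non-zero $w\in W$. For $u\in\xi(\eta)$ we have $h_ku\wedge h_kw\to 0$, where $h_ku\in\xi(\eta)$ and where $h_kw\in W$ has constant length. Hence $h_ku\to 0$, which proves (ii).
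\end{proof}

\begin{prop}\label{upper}
Suppose that $V_\RR$ comes from a form $V$ over $\QQ$ of Witt index two, and that $\Gamma$ preserves a lattice $L\subset V$. Then $\cd(\Gamma)\leqslant n-1$.
\end{prop}

\begin{proof}
Let $e,f\in L$ span a totally isotropic plane $\Pi\subset V_\RR$. By Lemma \ref{dim} (i), it suffices to find a continuous injection $\varphi$ from the compact space $\partial\Gamma$ to a connected non-compact manifold $Y$ of dimension $n-1$.

Suppose that $i=1$. We claim that no line $\xi(\eta)$ lies in $\Pi$. Otherwise $e\wedge f$ would belong to $\xi(\eta)\wedge\xi(\eta)^\perp$. By Lemma \ref{contract} (i), the non-zero elements $\gamma_k(e\wedge f)$ of the lattice $\bigwedge^2L$ would then tend to $0$, which is absurd.

By the claim and \eqref{perp}, the intersection $\Pi\cap\xi(\eta)^\perp$ is a line. Set
$$\varphi(\eta)=\xi(\eta)+\big(\Pi\cap\xi(\eta)^\perp\big).$$
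This is a continuous map to the space $Y$ of totally isotropic planes that meet $\Pi$ in exactly a line. It is injective, because a totally isotropic plane cannot contain two transverse lines. Intersection with $\Pi$ makes $Y$ a bundle over the circle of lines $\ell\subset\Pi$. The fibre over $\ell$ consists of the isotropic lines of $\ell^\perp/\ell$ other than $\Pi/\ell$. Since $\ell^\perp/\ell$ has signature $(n-1,1)$, this is a sphere $S^{n-2}$ minus a point. Thus $Y$ is as required.

Suppose that $i=2$. By Lemma \ref{contract} (ii), no plane $\xi(\eta)$ contains the lattice vector $e$. By \eqref{perp}, no $\xi(\eta)$ is orthogonal to $e$ either. Hence
$$\varphi(\eta)=\xi(\eta)\cap e^\perp$$
is a continuous map to the space $Y$ of isotropic lines of $e^\perp$ other than $\RR e$. It is injective, because transverse planes have zero intersection. Projection to $e^\perp/\RR e$ makes $Y$ a bundle over $S^{n-2}$ with fibre $\RR$. As $n\geqslant 3$, it is again as required.
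\end{proof}

\section{Proof of Theorems A and B}\label{s:pf}

\subsection{Proof of Theorem $\mathrm{A}'$}

We may assume that $\Delta$ is commensurable with the group $G$ of Section \ref{s:hyp}. For $j=1,2$, cover $Y_j$ by the interiors of finitely many caps $D_u$, $u\in U_j$. Take them so small that the two closed sets
$$Z_j=\bigcup_{u\in U_j}D_u$$
are disjoint, and let $\delta>0$ be their distance.

Let $K$ be given by Proposition \ref{choice} for $U=U_1\cup U_2$, and set $M=3K+1$. Choose $R\geqslant R_0(M)$ so large that a hyperplane at distance more than $R$ from $o$ has a cap of radius at most $\delta/(2M)$. Let $p$ and $A$ be given by Proposition \ref{choice} for this $R$, and let $\Gamma$ and $\Lambda$ be as in Section \ref{s:ch}. By Lemma \ref{scale} and Proposition \ref{choice} (iv), the maximal caps of $A$ satisfy the hypothesis of Lemma \ref{sparse}.

Since $U\subset A$, the set $\Lambda\subset\partial_\infty C$ is disjoint from $Y_1\cup Y_2$. Suppose that some path from $Y_1$ to $Y_2$ misses $\Lambda$. By Proposition \ref{chamber} (ii), it is covered by $Z_1$, $Z_2$ and finitely many maximal caps $D_v$ with $v\in A\setminus U$. The path is connected, so some chain of these closed sets, with consecutive terms meeting, leads from $Z_1$ to $Z_2$. The intermediate terms of a shortest such chain are maximal caps, and their union is connected and meets both $Z_1$ and $Z_2$. By Proposition \ref{choice} (iii), their radii are at most $\delta/(2M)$. Lemma \ref{sparse} bounds the diameter of their union by $\delta/2$, a contradiction.

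Thus $\Lambda$ meets every path from $Y_1$ to $Y_2$, and in particular it has at least two points. All its points are conical by Proposition \ref{chamber} (i). A discrete group with these two properties is convex cocompact \cite{BeM}, \cite{Bow}. Finally, $\Gamma\cap\Delta$ has finite index in $\Gamma$, so it is convex cocompact with the same limit set. It is torsion-free because $G(p)$ is. \qed

\subsection{Proof of Theorem A}

The boundary of a convex cocompact group is homeomorphic to its limit set. The limit set given by Theorem $\mathrm{A}'$ has disconnected complement in $S^{n-1}$. By Lemma \ref{dim} (ii), the corresponding group has cohomological dimension $n-1$.

Conversely, a convex cocompact subgroup of $\Delta$ cannot have the whole sphere as its limit set, since it would then be cocompact, and so would $\Delta$. Lemma \ref{dim} (i) gives $a(\Delta)\leqslant n-1$. \qed

\subsection{Proof of Theorem B}

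Suppose that $V$ has Witt index two. Then $V$ is defined over $\QQ$, and Proposition \ref{upper} gives $a(\Delta)\leqslant n-1$. By Lemma \ref{subform} (ii), $V$ has an isotropic subform of type $(n,1)$, so $\Delta$ contains a non-uniform arithmetic lattice of $\OO(n,1)$. By Theorem A, this lattice contains a convex cocompact subgroup of dimension $n-1$. That subgroup is $1$-Anosov in $\OO(n,2)$, and hence $a(\Delta)=n-1$.

Suppose that $V$ is anisotropic, or that $n=3$ and $V$ has Witt index one. By Lemma \ref{subform} (iii), $\Delta$ contains a torsion-free uniform lattice of $\OO(n,1)$. This is the fundamental group of a closed hyperbolic $n$-manifold, and it is $1$-Anosov in $\OO(n,2)$. With Lemma \ref{easy} we obtain $a(\Delta)=n$. \qed

\medskip
If $n=4$ and $V$ has Witt index one, then Lemma \ref{subform} (ii), Theorem A and Lemma \ref{easy} give $3\leqslant a(\Delta)\leqslant 4$, as stated in the introduction.

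\section{Applications}\label{s:app}

In odd dimensions, the Anosov subgroups of a lattice detect whether it is uniform.

\begin{coro}
Let $n\geqslant 5$ be odd and let $\Delta$ be a lattice in $\OO(n,2)$. Then $a(\Delta)=n$ if $\Delta$ is uniform, and $a(\Delta)=n-1$ otherwise.
\end{coro}

\begin{proof}
The lattice is defined by a form $V$ of type $(n,2)$. If $\Delta$ is uniform, then $V$ is anisotropic. Otherwise $V$ has Witt index two, by Lemma \ref{subform} (i). Now apply Theorem B.
\end{proof}

\begin{coro}\label{sp4}
We have $a(\Sp_4(\ZZ))=2$. A lattice in $\Sp_4(\RR)$ has an Anosov subgroup isomorphic to the fundamental group of a closed hyperbolic $3$-manifold if and only if it is not commensurable with a conjugate of $\Sp_4(\ZZ)$.
\end{coro}

\begin{proof}
The action on the primitive part of $\bigwedge^2\RR^4$ is an isogeny from $\Sp_4(\RR)$ onto the identity component of $\OO(3,2)$. It respects lattices and Anosov subgroups. The image of $\Sp_4(\ZZ)$ is defined by the primitive part of $\bigwedge^2\QQ^4$, which has Witt index two. A rational form of signature $(3,2)$ and Witt index two is isomorphic to $\la 1,-1,1,-1,c\ra$ with $c>0$, and these forms are all similar. So they define a single commensurability class up to conjugacy, that of $\Sp_4(\ZZ)$. Both statements now follow from Theorem B.
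\end{proof}

Finally, Theorem A determines $a(\SL_m(\ZZ))$ up to one.

\begin{coro}
For $m\geqslant 3$, the group $\SL_m(\ZZ)$ contains a $1$-Anosov subgroup of cohomological dimension $m-2$, and
$$m-2\leqslant a(\SL_m(\ZZ))\leqslant m-1.$$
\end{coro}

\begin{proof}
Apply Theorem A to the group of integral isometries of determinant $1$ of the form $x_1^2+\cdots+x_{m-1}^2-x_m^2$. For the upper bound, Canary--Tsouvkas \cite{CT} proved that a torsion-free Anosov subgroup of $\SL_m(\RR)$, $m\geqslant 3$, has cohomological dimension at most $m-1$.
\end{proof}

\begin{thebibliography}{GGKW}

\bibitem[BC]{BC} M. Baker, D. Cooper, {\it Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015), 1199--1228.

\bibitem[BeM]{BeM} A. Beardon, B. Maskit, {\it Limit points of Kleinian groups and finite sided fundamental polyhedra}, Acta Math. 132 (1974), 1--12.

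\bibitem[BBKS]{BBKS} M. Belolipetsky, N. Bogachev, A. Kolpakov, L. Slavich, {\it Subspace stabilisers in hyperbolic lattices}, arXiv:2105.06897.

\bibitem[BHW]{BHW} N. Bergeron, F. Haglund, D. Wise, {\it Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011), 431--448.

\bibitem[BM]{BM} M. Bestvina, G. Mess, {\it The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991), 469--481.

\bibitem[BPS]{BPS} J. Bochi, R. Potrie, A. Sambarino, {\it Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019), 3343--3414.

\bibitem[Bor]{Bor} A. Borel, {\it Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem[Bow]{Bow} B. Bowditch, {\it Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993), 245--317.

\bibitem[BrC]{BrC} E. Broman, F. Camia, {\it Universal behavior of connectivity properties in fractal percolation models}, Electron. J. Probab. 15 (2010), 1394--1414.

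\bibitem[CT]{CT} R. Canary, K. Tsouvkas, {\it Topological restrictions on Anosov representations}, J. Topol. 13 (2020), 1497--1520.

\bibitem[CF]{CF} D. Cooper, D. Futer, {\it Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019), 241--298.

\bibitem[Ga]{Ga} P. G\'acs, {\it Reliable computation with cellular automata}, J. Comput. System Sci. 32 (1986), 15--78.

\bibitem[GGKW]{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel, A. Wienhard, {\it Anosov representations and proper actions}, Geom. Topol. 21 (2017), 485--584.

\bibitem[GW]{GW} O. Guichard, A. Wienhard, {\it Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem[KW]{KW} J. Kahn, A. Wright, {\it Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021), 503--573.

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, {\it Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017), 808--898.

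\bibitem[La]{La} F. Labourie, {\it Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

\bibitem[Lee]{Lee} D. H. Lee, {\it Zariski dense hyperbolic 3-manifold groups in $\mathrm{SL}(4,\mathbb Z)$}, arXiv:2611.09051.

\bibitem[LM]{LM} J.-S. Li, J. Millson, {\it On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group}, Duke Math. J. 71 (1993), 365--401.

\bibitem[LR]{LR} D. Long, A. Reid, {\it Constructing thin subgroups in $\mathrm{SL}(4,\mathbb R)$}, Int. Math. Res. Not. (2014), 2006--2016.

\bibitem[MZ]{MZ} J. Masters, X. Zhang, {\it Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. 12 (2008), 2095--2171.

\bibitem[Mi]{Mi} J. Millson, {\it On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976), 235--247.

\bibitem[Mo]{Mo} D. W. Morris, {\it Introduction to arithmetic groups}, Deductive Press, 2015.

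\bibitem[S]{S} J.-P. Serre, {\it A course in arithmetic}, Graduate Texts in Math. 7, Springer, 1973.

\end{thebibliography}

\end{document}
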